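\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
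\newcommand{\bs}{\mathbf s}
\newcommand{\Dr}{\mathsf D}
\newcommand{\Vr}{\mathsf V}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfb}{\mathsf b}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}

\title{Supersymmetric Liouville}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the path integral of $\mathcal N=1$ super-Liouville theory on the sphere at weak coupling. In this model a free field $\phi$ and a Majorana fermion $(\psi,\bar\psi)$ interact through
\[
-i\mu\,\psi\bar\psi\, e^{\gamma\phi}+\frac{\mu^2}{4\pi\gamma^2}\,e^{2\gamma\phi}\,.
\]
Integrating out the fermion leaves the Pfaffian of a Dirac operator whose mass is a Gaussian multiplicative chaos (GMC). The logarithm of this Pfaffian and the bosonic potential both diverge like a power of the cut-off. We show that their difference converges and, which is the main point, that its exponential is uniformly integrable. For $\gamma<\gamma_0$, every $\mu>0$ and all insertions which satisfy the Seiberg bounds, this gives the correlation functions of Neveu--Schwarz vertex operators and smeared fermions. They are conformally covariant, with the predicted central charge $\frac32+6(\frac1\gamma+\frac\gamma2)^2$. Following an idea from Garban's work on dynamical Liouville, we treat the chaos as a positive measure rather than as a distribution. This bounds the Pfaffian in terms of masses of balls, however large the field is. The bound is then integrated with the help of an explicit supermartingale indexed by the scale.
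\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The model studied here is the supersymmetric counterpart of Liouville conformal field theory. We recall where it comes from and define its regularization, after which the results can be stated.

\subsection{Liouville theory and its supersymmetric extension}

Liouville theory was constructed on the sphere by David, Kupiainen, Rhodes and Vargas \cite{DKRV}. This led to proofs of the DOZZ formula \cite{KRV} and of the conformal bootstrap \cite{GKRV}. Other exponential interactions have been built since: Toda theories \cite{CRV,Yao}, Mabuchi--Liouville theory \cite{Mabuchi} and the Sinh-Gordon model \cite{GGV,ABBD}. All of them are purely bosonic.

Polyakov introduced the supersymmetric theory \cite{Polyakov} at the same time as the bosonic one, in order to describe fermionic strings (see also \cite{DHK}). Its \textbf{action} is
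\begin{align}\label{e.action}
\frac1{4\pi}\int\bigl(|\nabla\phi|^2+QR_g\phi\bigr)dv_g+S_{\mathrm{free}}(\psi,\bar\psi)
+\int\Bigl(-i\mu\,\psi\bar\psi\,e^{\gamma\phi}+\frac{\mu^2}{4\pi\gamma^2}e^{2\gamma\phi}\Bigr)dv_g\,,
\end{align}
where $S_{\mathrm{free}}$ is the action of a massless Majorana fermion, $\mu>0$, and
\[
Q:=\frac1\gamma+\frac\gamma2\,.
\]
Note that $Q$ differs from its bosonic value $\frac2\gamma+\frac\gamma2$. Physicists use the coupling $b=\gamma/\sqrt2$. They predict a conformal field theory with central charge $\frac32+6Q^2=\frac32+3(b+b^{-1})^2$, in which $e^{\alpha\phi}$ has weight $\Delta_\alpha=\frac\alpha2(Q-\frac\alpha2)$. Structure constants were proposed in \cite{RS,Pog} and the bootstrap is studied in \cite{BBNZ}.

As far as we know, the path integral of \eqref{e.action} had not been constructed for any $\gamma>0$. The closest rigorous works with interacting fermions are Seiler's treatment of the Yukawa$_2$ model \cite{Seiler} and the construction of Wess--Zumino models by Jaffe, Lesniewski and Weitsman \cite{JLW}. In both, the mass of the fermion is a polynomial in the boson.

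\subsection{The boson on the sphere}

We view $\Sp$ as the unit sphere of $\R^3$, with round metric $g_0$, area measure $dx$ and \textbf{chordal distance} $|x-y|$. Closed balls are written $B(x,r)$. By Archimedes' theorem,
\begin{align}\label{e.arch}
\int_{\Sp}F(|x-y|)\,dy=2\pi\int_0^2F(r)\,r\,dr\,.
\end{align}
Let $X$ be the Gaussian Free Field with zero average. Its covariance is $G(x,y)=\log\frac1{|x-y|}+\kappa_0$, with $\kappa_0=\log2-\frac12$. Writing $X_r$ for circle averages, the GMC measures are
\[
M_\beta(dx):=\lim_{r\to0}r^{\beta^2/2}e^{\beta X_r(x)}dx\,,\qquad 0<\beta<2\,.
\]
We use the following classical facts \cite{Kahane,RV,Shamov}. The limit exists in probability and has no atoms. The mass of a ball has all moments of order in $(-\infty,4/\beta^2)$. Up to the deterministic factor given by the variances, martingale approximations of the field lead to the same limit.

Let $\bM$ be the image of $dc\otimes\mathbb P$ under $(c,X)\mapsto c+X$. Fix distinct \textbf{punctures} $x_1,\dots,x_N$ and real numbers $\alpha_1,\dots,\alpha_N$, and put $\bs:=\sum_i\alpha_i-2Q$. With $V_\alpha(x)=\lim r^{\alpha^2/2}e^{\alpha\phi_r(x)}$, the measure
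\begin{align}\label{e.Lformal}
\bL(d\phi)=\prod_iV_{\alpha_i}(x_i)\;e^{-\frac Q{4\pi}\int R_{g_0}\phi\,dx}\;\bM(d\phi)
\end{align}
is defined as in \cite{DKRV} by a Cameron--Martin shift:
\begin{align}\label{e.L}
\int F\,d\bL:=e^{\frac{\kappa_0}2(\sum\alpha_i)^2}\prod_{i<j}|x_i-x_j|^{-\alpha_i\alpha_j}\int_\R e^{\bs c}\,\E\Bigl[F\Bigl(c+X+\sum_i\alpha_iG(x_i,\cdot)\Bigr)\Bigr]dc\,.
\end{align}
For such a field, $\mu e^{\gamma\phi}$ and $\mu^2e^{2\gamma\phi}$ are the positive measures
\begin{align}\label{e.mn}
m:=w\,M_\gamma\,,\qquad n:=w^2M_{2\gamma}\,,
\end{align}
where $w=\mu\exp(\gamma c+\gamma\sum_i\alpha_iG(x_i,\cdot))$.

\subsection{The weight under study}

If $x$ has stereographic coordinate $\mathsf z$, let $\zeta_x:=(\mathsf z,1)/\sqrt{1+|\mathsf z|^2}\in\CC^2$. The free fermion has propagators $\langle\psi(x)\psi(y)\rangle=S(x,y)$, $\langle\bar\psi(x)\bar\psi(y)\rangle=\overline{S(x,y)}$ and $\langle\psi\bar\psi\rangle=0$, where
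\begin{align}\label{e.S}
S(x,y):=\frac1{4\pi\det(\zeta_x,\zeta_y)}\,,\qquad|\det(\zeta_x,\zeta_y)|=\frac{|x-y|}2\,.
\end{align}
This is the spherical version of the Cauchy kernel. We fix a smooth nondecreasing function $\chi$, equal to $0$ on $[0,2]$ and to $1$ on $[4,\infty)$. For $\eps\in(0,1]$ we set
\[
S_\eps(x,y):=\chi\bigl(|x-y|/\eps\bigr)S(x,y)\,,\qquad A_\eps F(x):=\int S_\eps(x,y)F(y)\,m(dy)\,,
\]
and we regard $A_\eps$ as an operator on $L^2(m)$. By the rules of Gaussian Berezin integration, the expectation of $\exp(i\int\psi\bar\psi\,dm)$ for the propagator $S_\eps$ is the \textbf{Pfaffian} $\det(1+A_\eps^*A_\eps)^{1/2}$. This motivates the following definition.

\begin{definition}\label{d.W}
The regularized super-Liouville weight is
\[
W_\eps:=\det(1+A_\eps^*A_\eps)^{1/2}\,\exp\bigl(-\lambda_\eps\,n(\Sp)\bigr)\,,
\]
where
\begin{align}\label{e.lambda}
\lambda_\eps:=\frac1{4\pi}\int_0^\infty\chi(r/\eps)^2\,\frac{dr}{r^{1+\gamma^2}}=\frac{c_\chi\,\eps^{-\gamma^2}}{4\pi\gamma^2}\,,\qquad 4^{-\gamma^2}\le c_\chi\le2^{-\gamma^2}\,.
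\end{align}
\end{definition}

The constant $\frac1{4\pi\gamma^2}$ is the one which supersymmetry prescribes in \eqref{e.action}. The factor $c_\chi\eps^{-\gamma^2}$ converts the renormalized $e^{2\gamma\phi}$ into the square of the renormalized $e^{\gamma\phi}$ at the scale of the cut-off.

The same rules give the covariance of $\Psi=(\psi,\bar\psi)$ in the presence of the mass $m$. For a bounded measurable $f:\Sp\to\CC^2$, put $\mathbf S_\eps f:=\int\mathrm{diag}(S_\eps,\overline{S_\eps})(\cdot,y)f(y)\,dy$. The covariance of $\Psi(f)$ and $\Psi(f')$ is
\begin{align}\label{e.C}
\cC_\eps(f,f'):=\int f^{T}\,\mathbf S_\eps f'\,dx-\int(\mathbf S_\eps f)^{T}\,\mathsf Y\,(1-\mathbf A_\eps)^{-1}\mathbf S_\eps f'\,dm\,,
\end{align}
where
\[
\mathsf Y:=\begin{pmatrix}0&i\\-i&0\end{pmatrix},\qquad\mathbf A_\eps:=i\begin{pmatrix}0&A_\eps\\A_\eps^*&0\end{pmatrix}.
\]
The operator $\mathbf A_\eps$ is skew-adjoint on $L^2(m;\CC^2)$, so the inverse exists. The \textbf{regularized correlation functions} are
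\begin{align}\label{e.corr}
\Bigl\langle\prod_{i=1}^NV_{\alpha_i}(x_i)\prod_{a=1}^{2\ell}\Psi(f_a)\Bigr\rangle_\eps:=\int\Pf\bigl[\cC_\eps(f_a,f_{a'})\bigr]_{a,a'\le2\ell}\;W_\eps\;d\bL\,.
\end{align}

\subsection{Intermittency and fermions}

In bosonic Liouville theory the weight is $e^{-m(\Sp)}\le1$, so its integrability comes for free. Here two difficulties appear.
\begin{enumerate}
\item The bosonic potential has the good sign, but its divergent part is entirely used up in cancelling the divergence of the Pfaffian. (This is why physicists regard it as a contact term, in the spirit of \cite{GS}.) What remains has no evident sign.
\item The remainder is quadratic in $m$. Since $m$ is intermittent and has only finitely many moments, hypercontractivity says nothing about the exponential of such a quantity.
\end{enumerate}

Our starting point is an idea of Garban \cite[Section 4]{Garban}, which was developed further in \cite{ORW,HKK}. In the Liouville heat equation, he replaces the product estimates for distributions by the observation that a chaos is a \emph{positive measure}. All that matters is then the mass of small balls, which multifractal moment bounds control. We apply this to the Dirac operator. Positivity lets us work in $L^2(m)$, where the Pfaffian is positive and the resolvent is a contraction. It also yields a deterministic bound in which a ball of radius $r$ and mass larger than $r$ costs only $O(1)$, instead of $(m(B)/r)^2$. This removes the heavy tails.

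\subsection{Main results}

\begin{theorem}\label{th.main}
There exists $\gamma_0>0$ such that the following holds for all $\gamma\in(0,\gamma_0)$ and $\mu>0$. Assume the \textbf{Seiberg bounds}
\[
\alpha_i<Q\quad\text{for all }i\,,\qquad\sum_i\alpha_i>2Q\,.
\]
\begin{enumerate}
\item For each $c\in\R$, the weight $W_\eps$ converges in probability to a limit $W\in(0,\infty)$, and $\cC_\eps(f,f')$ converges to a limit $\cC(f,f')$. These limits do not depend on $\chi$.
\item For all $\ell\ge0$ and all bounded $f_1,\dots,f_{2\ell}$, the correlation functions \eqref{e.corr} are finite. As $\eps\to0$ they converge to the absolutely convergent integral
\[
\Bigl\langle\prod_iV_{\alpha_i}(x_i)\prod_a\Psi(f_a)\Bigr\rangle:=\int\Pf\bigl[\cC(f_a,f_{a'})\bigr]\,W\,d\bL\,.
\]
\end{enumerate}
In particular $0<\langle\prod_iV_{\alpha_i}(x_i)\rangle<\infty$, and $W\,d\bL$ can be normalized into a probability measure.
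\end{theorem}

Now let $g=e^{2\sigma}g_0$ with $\sigma$ smooth. We define $\bL_g$, $m^g$ and $n^g$ using the circles, the area and the curvature of $g$. The propagator becomes $e^{-(\sigma(x)+\sigma(y))/2}S(x,y)$. It is cut off by $\chi(d_g(x,y)/\eps)$, where
\[
d_g(x,y):=e^{(\sigma(x)+\sigma(y))/2}|x-y|
\]
agrees at short distances with the geodesic distance of $g$. Keeping the same $\lambda_\eps$, we obtain $W_\eps^g$ and $\cC^g_\eps$.

\begin{theorem}\label{th.weyl}
Under the same assumptions, $W^g_\eps$ and $\cC^g_\eps$ converge in measure on sets of finite $\bL_g$-measure, and
\begin{align}\label{e.pathwise}
W^g(\phi)=W(\phi+Q\sigma)\,.
\end{align}
The correlation functions built from the limits satisfy
\begin{multline*}
\Bigl\langle\prod_iV_{\alpha_i}(x_i)\prod_a\Psi(f_a)\Bigr\rangle_g\\
=e^{\frac{6Q^2}{24\pi}\int(|\nabla\sigma|^2+2\sigma)dx}\,\prod_ie^{-2\Delta_{\alpha_i}\sigma(x_i)}\,\Bigl\langle\prod_iV_{\alpha_i}(x_i)\prod_a\Psi(e^{3\sigma/2}f_a)\Bigr\rangle\,.
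\end{multline*}
\end{theorem}

We have normalized the partition functions of the free boson and of the free fermion to $1$. Restoring them adds their central charges $1$ and $\frac12$ to the coefficient $6Q^2$, which gives the predicted value $\frac32+6Q^2$.

\begin{corollary}\label{c.mobius}
For every M\"obius transformation $\omega$, with $|\omega'|$ measured in the round metric,
\[
\Bigl\langle\prod_iV_{\alpha_i}(\omega(x_i))\Bigr\rangle=\prod_i|\omega'(x_i)|^{-2\Delta_{\alpha_i}}\Bigl\langle\prod_iV_{\alpha_i}(x_i)\Bigr\rangle\,.
\]
\end{corollary}

\begin{remark}
The threshold $\gamma_0$ does not depend on $\mu$ or on the insertions, and no expansion in $\mu$ is used. On the other hand, we do not reach the whole expected range $\gamma<\sqrt2$. Nor do we prove the Ward identities of the supercurrent or the formulas of \cite{RS,Pog}. See Section \ref{s.comp}.
\end{remark}

\section{The case of the round metric}\label{s.round}

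In this section Theorem \ref{th.main} is reduced to two propositions.

\subsection{Splitting the weight}

We write $\|\cdot\|_p$ for Schatten norms of operators. For a nonnegative Hilbert--Schmidt operator $B$ with eigenvalues $b_j$, let $\det_2(1+B):=\prod_j(1+b_j)e^{-b_j}\in(0,1]$. This is a continuous function of $B$ for $\|\cdot\|_2$ (see \cite[Chapter 9]{Simon}). As in \cite{Seiler}, we isolate the quadratic term:
\begin{align}\label{e.split}
W_\eps={\det}_2(1+A_\eps^*A_\eps)^{1/2}\,e^{\cE_\eps}\,,\qquad\cE_\eps:=\tfrac12\|A_\eps\|_2^2-\lambda_\eps\,n(\Sp)\,.
\end{align}

\subsection{The two main estimates}

A function $w$ is called \textbf{admissible} if $w=w_0\prod_i|\cdot-x_i|^{-\gamma\alpha_i}$, where $w_0$ is smooth and positive and $\alpha_i<Q$ for all $i$. The measures $m,n$ are then given by \eqref{e.mn}.

\begin{proposition}\label{pr.conv}
Let $\gamma\le\frac14$ and let $w$ be admissible. Almost surely, $m$ and $n$ are finite,
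\begin{align}\label{e.frost}
\sup_xm(B(x,r))=o(r)\quad\text{as }r\to0\,,
\end{align}
and $A_\eps$ converges for $\|\cdot\|_4$ to an operator $A$. Moreover $\cE_\eps$ converges in probability to a finite limit $\cE$. Neither $A$ nor $\cE$ depends on $\chi$.
\end{proposition}

\begin{proposition}[Stability]\label{pr.stab}
There exist $\gamma_0\in(0,\frac14]$, $C<\infty$ and a centred Gaussian variable $\xi_0$ independent of $X$ with the following property. If $X$ is replaced by $X+\xi_0$, then for all $\gamma<\gamma_0$, all admissible $w$ and all $\eps\in(0,1]$,
\[
\E\bigl[W_\eps^2\,e^{2m(\Sp)}\bigr]\le C\,.
\]
\end{proposition}

The first proposition is proved in Section \ref{s.conv} and the second in Sections \ref{s.pos} and \ref{s.stab}. It is essential that $C$ does not depend on $w$.

\subsection{Proof of Theorem \ref{th.main}}

By Proposition \ref{pr.conv}, $A_\eps^*A_\eps\to A^*A$ for $\|\cdot\|_2$. Hence by \eqref{e.split}
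\[
W_\eps\longrightarrow W:={\det}_2(1+A^*A)^{1/2}e^{\cE}\in(0,\infty)\,.
\]
A shift of the zero mode by $c$ multiplies $A$ by $e^{\gamma c}$ and $\cE$ by $e^{2\gamma c}$, so $W$ is defined for all $c$ simultaneously. Next, $\mathbf S_\eps f$ converges uniformly, $\mathbf A_\eps$ converges in norm, and $\|(1-\mathbf A_\eps)^{-1}\|\le1$. Therefore $\cC_\eps(f,f')$ converges, and
\[
|\cC_\eps(f,f')|\le C\|f\|_\infty\|f'\|_\infty\bigl(1+m(\Sp)\bigr)\,.
\]
This proves (1).

For (2), we may replace $X$ by $X+\xi_0$ in \eqref{e.L}, since this only multiplies the integral by $\E[e^{-\bs\xi_0}]$. The integrand in \eqref{e.corr} is bounded in modulus by $CW_\eps e^{m(\Sp)/2}$. For fixed $c$ it is thus bounded in $L^2(\mathbb P)$ by Proposition \ref{pr.stab}, and so it converges in $L^1(\mathbb P)$. By Cauchy--Schwarz and the negative moments of GMC, for every $p>0$,
\[
\E\bigl[W_\eps e^{m(\Sp)/2}\bigr]\le C\,\E\bigl[e^{-m(\Sp)}\bigr]^{1/2}\le C_p\,(1\wedge e^{-pc})\,.
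\]
Since $\bs>0$, dominated convergence applies to the integral over $c$. \qed

\section{Moment estimates and removal of the cut-off}\label{s.conv}

Here we prove Proposition \ref{pr.conv}, so $\gamma\le\frac14$.

\subsection{Outline}

For a Borel set $D$ and a deterministic kernel $F$ with
\begin{align}\label{e.F}
|F(x,y)|\le\eps^{-2}\,\one_{|x-y|\le\eps}\,,
\end{align}
we introduce
\begin{align*}
Z_D(F)&:=\int_D\int F(x,y)\,m(dy)\,m(dx)-\int_D\Bigl(\int\frac{F(x,y)}{|x-y|^{\gamma^2}}\,dy\Bigr)n(dx)\,,\\
\Sigma_D(\eps)&:=\eps^{-4}\int_Dm(B(x,\eps))^3\,m(dx)\,.
\end{align*}
The index is dropped when $D=\Sp$. The first quantity is the error in the operator product expansion of $e^{\gamma\phi}$ with itself. The second controls Schatten norms. We bound both where $w$ is regular, and then sum over dyadic annuli around the punctures, as in \cite{DKRV}.

\subsection{Away from the punctures}

\begin{lemma}\label{l.local}
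Let $\eps\le r\le1$ and let $D$ have diameter at most $2r$. Define $m,n$ from a weight $w$ and from a field $X'$ which differs from $X$ by a jointly Gaussian centred constant. Suppose that on the $\eps$-neighbourhood of $D$ the covariance of $X'$ is $\log\frac r{|x-y|}+H(x,y)$, and that $H$ and $w$ are bounded by $K_0$ and $K_0/r$-Lipschitz there. Then, with $C=C(K_0)$,
\[
\E\,m(D)\le Cr^{1+\gamma Q},\quad\E\,n(D)\le Cr^{\gamma^2+2\gamma Q},\quad\E\bigl[Z_D(F)^2+\Sigma_D(\eps)\bigr]\le Cr^{4\gamma Q}\Bigl(\frac\eps r\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
For $\beta_j\in\{\gamma,2\gamma\}$ with $\sum\beta_j\le4\gamma$, the expectation of $\prod_jM_{\beta_j}(dy_j)$ for the field $X'$ has density
\[
r^{(\sum\beta_j)^2/2}\,\exp\Bigl(\frac12\sum_{j,l}\beta_j\beta_lH(y_j,y_l)\Bigr)\prod_{j<l}|y_j-y_l|^{-\beta_j\beta_l}\,.
\]
Since $\gamma Q=1+\gamma^2/2$, the first two bounds follow. Next let
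\[
\Phi(y_1,y_2;y_3,y_4):=r^{8\gamma^2}e^{\frac{\gamma^2}2\sum_{j,l}H(y_j,y_l)}\prod_{j=1}^4w(y_j)\prod_{j\le2<l}|y_j-y_l|^{-\gamma^2}
\]
and $\tilde F(x,y):=\one_D(x)F(x,y)|x-y|^{-\gamma^2}$. The same formula shows that $\E Z_D(F)^2$ is the integral of $\tilde F(x,y)\tilde F(x',y')$ against
\[
\Phi(x,y;x',y')-\Phi(x,x;x',y')-\Phi(x,y;x',x')+\Phi(x,x;x',x')\,.
\]
If $|x-x'|\ge4\eps$, this expression is $O(r^{8\gamma^2}\eps|x-x'|^{-1-4\gamma^2})$. As $\int|\tilde F(x,y)|dy\le C\eps^{-\gamma^2}$, this region contributes at most
\[
Cr^{8\gamma^2}\eps^{1-2\gamma^2}r^{3-4\gamma^2}=Cr^{4\gamma Q}(\eps/r)^{1-2\gamma^2}\,.
\]
If $|x-x'|<4\eps$, the four points are within $6\eps$ of each other. The whole integrand is then at most $Cr^{8\gamma^2}\eps^{-4}\sum|a-a'|^{-6\gamma^2}$, where the sum runs over the six pairs among $x,y,x',y'$. This region contributes at most
\[
Cr^{8\gamma^2}\eps^{-4}\,r^2\eps^{6-6\gamma^2}=Cr^{4\gamma Q}(\eps/r)^{2-6\gamma^2}\,.
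\]
The last computation also bounds $\E\Sigma_D(\eps)$.
\end{proof}

\subsection{Near the punctures}

\begin{lemma}\label{l.global}
Let $w$ be admissible. Then $m$ and $n$ are a.s.\ finite. There exist $\tau\in(0,1)$, $\delta>0$ and $C$ such that, for all small $\eps$ and all $F$ satisfying \eqref{e.F},
\[
\E|Z(F)|^\tau+\E\,\Sigma(\eps)^\tau\le C\eps^\delta\,.
\]
\end{lemma}

\begin{proof}
Fix $r_0\le1$ such that the balls $B(x_i,2r_0)$ are disjoint. Outside the balls $B(x_i,r_0/2)$ we use Lemma \ref{l.local} with $r=1$ and $X'=X$.

Now fix $i$. For $r=2^{-j}r_0$, $j\geq0$, let $D_r:=\{r/4<|x-x_i|\le r/2\}$ and $X':=X-X_r(x_i)$. Put $\eta(a):=-\frac12\log(1-a^2/4)$. In stereographic coordinates one sees that, for $x\in B(x_i,r)$, the average of $\log\frac1{|x-\cdot|}$ over $\partial B(x_i,r)$ is $\log\frac1r+\eta(|x-x_i|)$. Hence $X_r(x_i)$ has variance $\log\frac1r+O(1)$, and on $B(x_i,r)$ the field $X'$ has a covariance of the required form, with
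\[
H(x,y)=\eta(r)-\eta(|x-x_i|)-\eta(|y-x_i|)\,.
\]
We apply Lemma \ref{l.local} to $X'$ and to the weight $r^{\gamma\alpha_i}w$. In terms of
\[
\Xi_r:=r^{\gamma(Q-\alpha_i)}e^{\gamma X_r(x_i)}\,,
\]
it gives
\[
m(D_r)=r\,\Xi_r\,O_1\,,\qquad n(D_r)=r^{\gamma^2}\Xi_r^2\,O_2\,,\qquad Z_{D_r}(F)^2+\Sigma_{D_r}(\eps)=(\eps/r)^{1/2}\,\Xi_r^4\,O_3\,,
\]
where $O_j\ge0$ and $\E O_j\le C$. The third identity is used only for $r\ge8\eps$.

We have $\E\,\Xi_r^a\le Cr^{a\gamma(Q-\alpha_i)-a^2\gamma^2/2}$. Because $\alpha_i<Q$, this is a positive power of $r$ when $a>0$ is small. By H\"older's inequality, every small enough positive moment of $\Xi_rO_1$, $\Xi_r^2O_2$ and $\Xi_r^4O_3$ is then bounded by a positive power of $r$.

We sum over $r$ using the subadditivity of $a\mapsto a^\tau$. First, $m$ and $n$ are finite, and every small enough positive moment of
\begin{align}\label{e.inner}
\eps^{-1}m(B(x_i,5\eps))\qquad\text{and}\qquad\eps^{-\gamma^2}n(B(x_i,5\eps))
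\end{align}
is bounded by a positive power of $\eps$. Second, the annuli with $r\ge8\eps$ contribute at most $C\sum_{r\ge8\eps}r^{\delta'}(\eps/r)^{\tau/4}$ for some $\delta'>0$, which is bounded by a positive power of $\eps$. Finally, the other annuli lie in $B(x_i,4\eps)$. Their contribution to $|Z(F)|$ is at most the square of the first quantity in \eqref{e.inner} plus a constant times the second. Their contribution to $\Sigma(\eps)$ is at most the fourth power of the first.
\end{proof}

\subsection{Proof of Proposition \ref{pr.conv}}

By Lemma \ref{l.global} and Borel--Cantelli, $\Sigma(2^{-j})$ a.s.\ decays geometrically. Since $(m(B(x,r))/r)^4\le16\,\Sigma(2r)$, this gives \eqref{e.frost}.

If an operator $B$ on $L^2(m)$ has a kernel bounded by $\eps^{-1}\one_{|x-y|\le\eps}$, then
\begin{align}\label{e.S4}
\|B\|_4^4=\Tr(B^*BB^*B)\le C\,\Sigma(2\eps)\,.
\end{align}
Hence $\|A_{\eps'}-A_\eps\|_4^4\le C\,\Sigma(8\eps)$ for all $\eps'\in[\eps/2,\eps]$, and $A_\eps$ converges a.s.

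For $\eps'\le\eps\le\frac12$, formulas \eqref{e.arch} and \eqref{e.lambda} give the exact identity
\[
\cE_{\eps'}-\cE_\eps=Z\bigl(\tfrac12|S_{\eps'}|^2-\tfrac12|S_\eps|^2\bigr)\,.
\]
For $\eps'\in[\eps/2,\eps]$, this kernel is a bounded multiple of one which satisfies \eqref{e.F} at scale $4\eps$. Thus $\E|\cE_{\eps'}-\cE_\eps|^\tau\le C\eps^\delta$, and $\cE_\eps$ is Cauchy in $L^\tau$. The same two arguments apply to the difference between two cut-off functions at the same $\eps$. So the limits do not depend on $\chi$. \qed

\section{Bounding the Pfaffian by means of positivity}\label{s.pos}

This section is deterministic. Here and in the next section $\gamma\le\frac14$ and $\eps=e^{-T}$. The constants $C$ depend only on the auxiliary functions $\chi$, $\vartheta$ and $k$ (the last two are introduced below). \emph{They do not depend on $\gamma$, $T$, $m$ or $w$.}

\subsection{Light and heavy balls}

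For $u\ge0$ let
\[
q_u:=\tfrac12|S_{e^{-u}}|^2\,,\qquad\rho_u:=\partial_uq_u\,,\qquad\theta_u:=e^{-\gamma^2(u-T)_+}\,.
\]
Then $q_0=0$ and $0\le\rho_u\le Ce^{2u}$, and $\rho_u$ is supported in $\{2e^{-u}\le|x-y|\le4e^{-u}\}$. Also $\theta_t\le\theta_u\le\theta_te^{\gamma^2(t-u)}$ for $u\le t$.

We index balls by $p=(u,z)\in[0,\infty)\times\Sp$ and set
\[
B_p:=B(z,e^{-u})\,,\qquad B_p^*:=B(z,5e^{-u})\,,\qquad\nu(dp):=\pi^{-1}e^{2u}\,du\,dz\,.
\]
Note that $\pi^{-1}e^{2u}\int\one_{B_p}(x)\,dz=1$ for all $x$ and $u$. The \textbf{local mass} and the \textbf{local energy} of a positive measure $m$ are
\[
s_p(m):=e^u\,m(B_p^*)\,,\qquad e_p(m):=\iint\one_{B_p}(x)\rho_u(x,y)\,m(dx)\,m(dy)\le Cs_p(m)^2\,.
\]
Fix a smooth $\vartheta:\R_+\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Given a constant $C_*>0$, define
\begin{align}\label{e.G}
\Gamma_p(m):=\one_{u\le T}\bigl(1-\vartheta(s_p)\bigr)e_p+C_*\,\theta_u\,\vartheta(s_p)\,,\qquad\cG_t(m):=\int_{u\le t}\Gamma_p(m)\,\nu(dp)\,.
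\end{align}
Thus a light ball pays its exact energy, while a heavy ball pays a constant.

\begin{proposition}\label{pr.det}
The constant $C_*$ can be chosen so that, for every finite positive measure $m$ satisfying \eqref{e.frost},
\[
\tfrac12\log\det(1+A_\eps^*A_\eps)+m(\Sp)\le C_*+\cG_\infty(m)\,.
\]
\end{proposition}

The coefficient of $e_p$ in \eqref{e.G} has to be exactly $1$. Any loss would spoil the cancellation with $\lambda_\eps n(\Sp)$.

\subsection{Counting heavy balls}

The mass of a very heavy ball has to be shared among many smaller heavy balls. The next lemma makes this quantitative.

\begin{lemma}\label{l.count}
Under \eqref{e.frost},
\[
m(\Sp)+\int\theta_u\,s_p\,\one_{s_p>45}\,d\nu\le C+C\int\theta_u\,\one_{s_p\ge2}\,d\nu\,.
\]
\end{lemma}

\begin{proof}
Let $j(x)$ be the largest integer $j\ge0$ with $e^jm(B(x,10e^{-j}))>15$, and $j(x):=0$ if there is none. It is finite by \eqref{e.frost}. If $x\in B_p^*$ and $s_p>45$, then $j=\lfloor u\rfloor$ has this property, so $u<j(x)+1$. By Fubini and $\theta_je^j\ge1$, the left-hand side is at most
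\[
\int\Bigl(1+25\int_0^{j(x)+1}\theta_ue^u\,du\Bigr)m(dx)\le C\sum_{j\ge0}\theta_j\,e^j\,m\{x:j(x)=j\}\,.
\]
In $\{x:j(x)=j\}$, choose a maximal family of points with mutual distances larger than $e^{-j}$, and call $N_j$ its cardinality. Each of these points satisfies
\[
m(B(x,e^{-j}))\le m(B(x,10e^{-j-1}))\le15e^{-j-1}\,.
\]
So the sum is at most $C\sum_j\theta_jN_j$. Clearly $N_0+N_1\le C$.

To a chosen point $x$ with $j\ge2$ we attach the set of $p=(u,z)$ such that $j-2<u<j-1$ and $|z-x|\le e^{-j}/2$. These sets are disjoint and have $\nu$-measure at least $e^{-4}/4$. On such a set $\theta_u\ge\theta_j$ and $B_p^*\supset B(x,10e^{-j})$, whence $s_p\ge15e^{-2}>2$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{pr.det}}

We use the following inequality, for $A'$ Hilbert--Schmidt and $A''$ trace class:
\begin{align}\label{e.pert}
\tfrac12\log\det\bigl(1+(A'+A'')^*(A'+A'')\bigr)\le\tfrac12\|A'\|_2^2+\tfrac12\|A''\|_1\,.
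\end{align}
It is clear when $A''=0$. In general, along $B=A'+aA''$ the derivative in $a$ of the left-hand side is $\mathrm{Re}\Tr[(1+B^*B)^{-1}B^*A'']$, and $\|(1+B^*B)^{-1}B^*\|\le\frac12$.

Write $\chi_u:=\chi(e^u|x-y|)$, and let $A^{(p)}$ be the operator on $L^2(m)$ with kernel $\one_{B_p}(x)\,\partial_u\chi_u\,S(x,y)$. Then $A_\eps=\int_{u\le T}A^{(p)}d\nu$. Let $A'$ be the part of this integral where $s_p\le45$, and let $A''$ be the rest.

\medskip\noindent\textbf{Light balls.}
The kernel of $A'$ is $S(x,y)\int_0^Ta_u(x)\,\partial_u\chi_u\,du$, where
\[
a_u(x):=\pi^{-1}e^{2u}\int\one_{B_p}(x)\one_{s_p\le45}\,dz\in[0,1]\,.
\]
Since $\partial_u\chi_u\ge0$,
\[
\Bigl(\int_0^Ta_u\,\partial_u\chi_u\,du\Bigr)^2=2\int_0^Ta_u\,\partial_u\chi_u\Bigl(\int_0^ua_v\,\partial_v\chi_v\,dv\Bigr)du\le\int_0^Ta_u\,\partial_u(\chi_u^2)\,du\,.
\]
Using $e_p\le Cs_p^2$, we deduce
\[
\tfrac12\|A'\|_2^2\le\int_{u\le T}e_p\one_{s_p\le45}\,d\nu\le\int_{u\le T}\bigl[(1-\vartheta(s_p))e_p+C\vartheta(s_p)\bigr]d\nu\,.
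\]

\noindent\textbf{Heavy balls.}
We claim that $\|A^{(p)}\|_1\le Cs_p$. By \eqref{e.S}, the kernel of $A^{(p)}$ is
\[
\one_{B_p}(x)\one_{B_p^*}(y)\;\overline{\det(\zeta_x,\zeta_y)}\;e^{2u}\,\Theta\bigl(e^u(x-y)\bigr)\,,\qquad\Theta(v):=\frac{\chi'(|v|)}{\pi|v|}\,,
\]
and $\Theta\in C_c^\infty(\R^3)$. Fourier inversion writes $\Theta(e^u(x-y))$ as an absolutely convergent integral of rank-one kernels of modulus one. On $B_p^*\times B_p^*$ it thus has trace norm at most $Cm(B_p^*)$. Next we expand the determinant in an $SU(2)$ basis whose first vector lies above $z$. The second coordinate of $\zeta_x$ has modulus $|x-z|/2$. So on $B_p^*\times B_p^*$ the determinant is a sum of two products $F_1(x)F_2(y)$ with $\|F_1\|_\infty\|F_2\|_\infty\le Ce^{-u}$. This proves the claim.

Lemma \ref{l.count} now gives $\frac12\|A''\|_1+m(\Sp)\le C+C\int\theta_u\vartheta(s_p)\,d\nu$. We conclude by \eqref{e.pert}. \qed

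\section{Stability}\label{s.stab}

In this section we prove Proposition \ref{pr.stab}.

\subsection{Outline}

By Proposition \ref{pr.det}, we need an exponential moment of $\cG_\infty(m)-\lambda_\eps n(\Sp)$. We reveal the field scale by scale and apply It\^o's formula. This is the martingale form of the renormalization group, used for Sine-Gordon in \cite{BK,LRV}.

Given the scales larger than $e^{-t}$, the conditional expectation of $\cE_\eps$ turns out to be the energy of those scales minus a \emph{Dirichlet form}, whose killing rate is of order $\gamma^{-2}$. We truncate the density of the chaos at height $e^t$ inside this form. As $t$ grows the truncation is released, and this creates a drift of order $\gamma^{-2}$ with the good sign. For small $\gamma$ it absorbs every error term, whatever the configuration of the field.

\subsection{Decomposition into scales}

We obtain the free field by restricting a log-correlated field on $\R^3$ (see \cite{DRSV} for such fields). Let $k=k_0*k_0$, where $k_0\ge0$ is smooth and radial on $\R^3$, is supported in $\{|v|\le\frac1{20}\}$, and satisfies $\int k_0^2=1$. Then $0\le k\le1$ and $1-k(v)\le C|v|^2$. Put
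\[
K(v):=\int_0^\infty k(e^uv)\,du\,,\qquad K^-(v):=\int_{-\infty}^0\bigl(1-k(e^uv)\bigr)du\,.
\]
The function $K^-$ is smooth and $0\le K^-(v)\le C|v|^2$. A shift of $u$ shows that, for some constant $\kappa_1$,
\begin{align}\label{e.K}
K(v)=\log\frac1{|v|}+\kappa_1+K^-(v)\,.
\end{align}
Given a white noise $\mathsf W$ on $\R\times\R^3$, define for $x\in\Sp$
\begin{align*}
X^t(x)&:=\int_0^t\!\!\int e^{3u/2}k_0(e^u(x-v))\,\mathsf W(du,dv)\,,\\
X^-(x)&:=\int_{-\infty}^0\!\int e^{3u/2}\bigl[k_0(e^u(x-v))-k_0(e^uv)\bigr]\mathsf W(du,dv)\,.
\end{align*}
Each $X^t(x)$ is a Brownian motion in $t$, and
\[
d\langle X(x),X(y)\rangle_t=k_t(x,y)\,dt\,,\qquad k_t(x,y):=k(e^t(x-y))\,.
\]
The field $X^-$ is smooth and independent of $(X^t)$, with covariance $K^-(x)+K^-(y)-K^-(x-y)$. By \eqref{e.K}, the covariance of $X^-+X^\infty$ on $\Sp$ is $\log\frac1{|x-y|}$ plus a constant. Hence $X^-+X^\infty=X+\xi_0$, where $X$ is the free field and the spherical average $\xi_0$ is independent of it. This defines the variable $\xi_0$ of Proposition \ref{pr.stab}.

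It is enough to prove that proposition with $w\wedge a$ in place of $w$, uniformly in $a>0$. Indeed $A_\eps$ is unitarily equivalent to the operator with kernel $\sqrt{w(x)}S_\eps(x,y)\sqrt{w(y)}$ on $L^2(M_\gamma)$. The truncated kernels converge to this one for $\|\cdot\|_2$ as $a\to\infty$, and Fatou's lemma applies. Note that \eqref{e.frost} survives the truncation.

We also condition on $X^-$. There is then a fixed continuous $\tilde w\ge0$ such that, with $m_t:=\tilde w\,e^{\gamma X^t-\gamma^2t/2}$, almost surely
\begin{align}\label{e.mart}
m_t(x)\,dx\to m\ \text{ weakly}\,,\qquad e^{\gamma^2(\kappa_1-t)}\int m_t^2\,dx\to n(\Sp)\,.
\end{align}

\subsection{The Dirichlet form and its truncation}

Define
\[
J_t(x,y):=(q_T-q_{t\wedge T})(x,y)\,e^{\gamma^2K(e^t(x-y))}\,,\qquad\Lambda_t:=\lambda_\eps e^{\gamma^2(\kappa_1-t)}-\int J_t(x,y)\,dy\,.
\]
By rotation invariance $\Lambda_t$ does not depend on $x$. These definitions come from the formula
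\[
\E\bigl[\cE_\eps\,\big|\,(X^u)_{u\le t}\bigr]=\iint q_{t\wedge T}\,m_tm_t-\Lambda_t\int m_t^2-\frac12\iint J_t\,\bigl(m_t(x)-m_t(y)\bigr)^2\,,
\]
which we shall not need. From now on we write $r:=e^t|x-y|$. The kernel $J_t$ is bounded and satisfies
\begin{align}\label{e.J}
0\le J_t\le Ce^{2t}r^{-2-\gamma^2}\one_{r\le4}\one_{t<T}\,,\qquad\text{so that}\qquad\int J_t\,r^{1/4}\,dy\le C\one_{t<T}\,.
\end{align}
We have $\partial_tK(e^t(x-y))=-k_t(x,y)$, and $K(e^t(x-y))=0$ on the support of $\rho_t$. With $\rho_t^T:=\one_{t<T}\,\rho_t$, it follows that
\begin{align}\label{e.flow}
\partial_tJ_t=-\rho^T_t-\gamma^2k_tJ_t\,,\qquad\partial_t\Lambda_t=-\gamma^2\Lambda_t+\int\rho^T_t\,dy-\gamma^2\int(1-k_t)J_t\,dy\,.
\end{align}

\begin{lemma}\label{l.Lambda}
If $\gamma$ is small enough, then $\dfrac{\theta_t}{20\gamma^2}\le\Lambda_t\le\dfrac{\theta_t}{10\gamma^2}$ for all $t,T\ge0$.
\end{lemma}

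\begin{proof}
For $t\ge T$ we have $\Lambda_t=e^{\gamma^2\kappa_1}\lambda_1\theta_t$. For $t<T$ and $r\le4$, \eqref{e.K} gives $e^{\gamma^2K(e^t(x-y))}=e^{\gamma^2\kappa_1}r^{-\gamma^2}(1+O(r^2))$. So by \eqref{e.arch} and \eqref{e.lambda},
\[
\int J_t\,dy=e^{\gamma^2(\kappa_1-t)}(\lambda_\eps-\lambda_{e^{-t}})+O(1)\,,
\]
that is, $\Lambda_t=e^{\gamma^2\kappa_1}\lambda_1+O(1)$. In both cases $\gamma^2\Lambda_t/\theta_t\to\frac1{4\pi}$ as $\gamma\to0$, uniformly in $t$ and $T$.
\end{proof}

We assume from now on that $\gamma$ is this small. The \textbf{truncated density} is
\[
f_t:=\frac{m_t}{\sqrt{1+e^{-2t}m_t^2}}\,,\qquad h_t:=e^{-t}f_t\in[0,1]\,.
\]
We often drop the index $t$. Since $dm_t=\gamma m_t\,dX^t$, It\^o's formula gives
\begin{align}\label{e.df}
df=e^t\sfa(h)\,dt+\gamma e^t\sfb(h)\,dX^t\,,
\end{align}
where
\[
\sfa(h):=h^3-\tfrac32\gamma^2h^3(1-h^2)\,,\qquad\sfb(h):=h-h^3\,.
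\]
For a function $F$ on $\Sp$, let $[F]:=F(x)-F(y)$. We truncate the increments as well, and put
\[
v:=\frac{[f]^2}{e^{3t}|x-y|}=\frac{[h]^2}r\,,\qquad P:=\frac{[f]^2}{1+v}\,,\qquad\cN_t:=\Lambda_t\int f^2+\frac12\iint J_t\,P\,.
\]
The errors will be measured by
\[
I_3(t):=\theta_te^{2t}\int h^3\,,\qquad I_4(t):=\theta_te^{2t}\int h^4\le I_3(t)\,.
\]

\subsection{Drift computations}

Every process $U$ below has the form
\[
dU=\Dr U\,dt+\gamma\int j_t(x)\,dX^t(x)\,dx\,.
\]
For fixed $T$ all integrands are bounded on bounded time intervals, which justifies It\^o's formula and the stochastic Fubini theorem. Let $\Vr U:=d\langle U\rangle_t/dt$. Since $\int k_t(x,y)dy\le\frac\pi{100}e^{-2t}$,
\begin{align}\label{e.QV}
\Vr U=\gamma^2\iint k_t(x,y)\,j_t(x)j_t(y)\le\frac{\pi\gamma^2}{100}\,e^{-2t}\int j_t^2\,.
\end{align}

\begin{lemma}\label{l.N}
We have
\begin{align*}
\Dr\cN&\ge\iint\rho_t^T\,f(x)f(y)+\frac32\,\Lambda_te^{2t}\int h^4-CI_4\,,\\
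\Vr\cN&\le\frac1{25}\,\Lambda_te^{2t}\int h^4+CI_3\,.
\end{align*}
\end{lemma}

\begin{proof}
\textbf{The killing term.}
One checks that
\[
2h\sfa(h)+\gamma^2\sfb(h)^2-\gamma^2h^2\ge(2-5\gamma^2)h^4\ge\tfrac32h^4\,.
\]
By \eqref{e.flow} and \eqref{e.df},
\begin{align}\label{e.kill}
\Dr\Bigl(\Lambda_t\int f^2\Bigr)\ge\iint\bigl(\rho^T_t-\gamma^2(1-k_t)J_t\bigr)f(x)^2+\frac32\Lambda_te^{2t}\int h^4\,.
\end{align}

\noindent\textbf{The jump term.}
As a function of $t$ and of $\xi=[f]$, the quantity $P$ has derivatives
\[
\partial_tP=\frac{3\xi^2v}{(1+v)^2}\,,\qquad\partial_\xi P=\frac{2\xi}{(1+v)^2}\,,\qquad\tfrac12\partial_\xi^2P=\beta(v):=\frac{1-3v}{(1+v)^3}\,.
\]
Write $h_x=h(x)$ and $\sfb_x=\sfb(h_x)$. The bracket of $[f]$ grows at the rate $\gamma^2e^{2t}\{k_t[\sfb]^2+(1-k_t)(\sfb_x^2+\sfb_y^2)\}$. Therefore
\[
e^{-2t}\bigl(\Dr P-\gamma^2k_tP\bigr)=\mathrm{(i)}+\mathrm{(ii)}\,,
\]
where
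\begin{align*}
\mathrm{(i)}&:=\frac{3[h]^2v+2[h][\sfa]}{(1+v)^2}+\gamma^2k_t\Bigl([\sfb]^2\beta(v)-\frac{[h]^2}{1+v}\Bigr)\,,\\
\mathrm{(ii)}&:=\gamma^2(1-k_t)(\sfb_x^2+\sfb_y^2)\,\beta(v)\,.
\end{align*}
We claim that $\mathrm{(i)}\ge0$. We have $[h]^2-2[h][h^3]\le[\sfb]^2\le4[h]^2$ and $\beta(v)\ge(1-4v)/(1+v)^2$. Hence
\[
[\sfb]^2\beta(v)-\frac{[h]^2}{1+v}\ge-\frac{2[h][h^3]+17[h]^2v}{(1+v)^2}\,.
\]
Since $0\le k_t\le1$ and $[h][h^3]\ge0$, this gives
\[
(1+v)^2\,\mathrm{(i)}\ge(3-17\gamma^2)[h]^2v+2[h]\,[\sfa-\gamma^2h^3]\,.
\]
The function $\sfa(h)-\gamma^2h^3=(1-\frac52\gamma^2)h^3+\frac32\gamma^2h^5$ is increasing, so the claim follows.

For (ii) we use $\beta(v)\ge1-6v$, $v\le(h_x^2+h_y^2)/r$, $h^2-2h^4\le\sfb(h)^2\le h^2$ and $1-k_t\le Cr^2$. For $r\le4$ these give
\[
\mathrm{(ii)}\ge\gamma^2(1-k_t)(h_x^2+h_y^2)-Cr\,(h_x^4+h_y^4)\,.
\]
By \eqref{e.J}, \eqref{e.flow} and $P\le[f]^2$, we obtain
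\[
\Dr\Bigl(\frac12\iint J_tP\Bigr)\ge-\frac12\iint\rho^T_t\,[f]^2+\gamma^2\iint(1-k_t)J_t\,f(x)^2-CI_4\,.
\]
When we add \eqref{e.kill}, the terms containing $(1-k_t)J_t$ cancel. The terms containing $\rho_t^T$ combine into $\iint\rho^T_tf(x)f(y)$. This proves the first inequality.

\medskip\noindent\textbf{The bracket.}
For the killing term, $|j_t|\le2\Lambda_te^{2t}h^2$. By \eqref{e.QV} and $\gamma^2\Lambda_t\le\frac1{10}$, its bracket grows at a rate at most $\frac1{50}\Lambda_te^{2t}\int h^4$.

For the jump term, $j_t(x)=e^t\sfb_x\int J_t\,\partial_\xi P\,dy$, and
\[
|\partial_\xi P|\le2e^t\bigl(|[h]|\wedge r^{1/2}\bigr)\le2e^t\,r^{1/4}(h_x+h_y)^{1/2}\,.
\]
By Cauchy--Schwarz and \eqref{e.J},
\[
e^{-2t}\int j_t^2\le Ce^{2t}\iint J_t\,r^{1/4}\,h_x^2(h_x+h_y)\le CI_3\,.
\]
We conclude with $\Vr(U+U')\le2\Vr U+2\Vr U'$.
\end{proof}

\begin{lemma}\label{l.G}
The process $\cG:=\cG_t(f_t\,dx)$ satisfies
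\[
\Dr\cG\le\iint\rho_t^T\,f(x)f(y)+CI_3\,,\qquad\Vr\cG\le CI_3\,.
\]
\end{lemma}

\begin{proof}
For $u\le t$, let $\bar h_u(x)$ be the average of $h_t$ over $B(x,10e^{-u})$, and put
\[
h^*(x):=\int_0^te^{-(t-u)/4}\,\bar h_u(x)\,du\le4\,.
\]
Averaging is a contraction of $L^3(\Sp)$, so $\|\bar h_u\|_{L^3}\le\|h\|_{L^3}$ and $\|h^*\|_{L^3}\le4\|h\|_{L^3}$. Moreover
\begin{align}\label{e.sp}
s_p(f_t)\le Ce^{t-u}\,\bar h_u(x)\qquad\text{for }x\in B_p^*\,.
\end{align}

We denote by primes the variational derivatives with respect to the density. Those of $s_p$ and $e_p$ are $s_p'=e^u\one_{B_p^*}$ and $0\le e_p'\le Ce^us_p\one_{B_p^*}$. The kernel $e_p''(x,y)$ vanishes when $|x-y|<2e^{-u}$, and in particular on the support of $k_t$. Recall that $\Gamma_p$ is constant where $s_p\ge2$, and that $\vartheta'$ is supported in $[1,2]$. It follows that
\[
|\Gamma_p'(x)|\le C\theta_ue^u\,s_p^{1/2}\,\one_{B_p^*}(x)\,,\qquad|\Gamma_p''(x,y)|\le C\theta_ue^{2u}\,s_p\,\one_{B_p^*}(x)\,,
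\]
the second bound being valid on the support of $k_t$. We integrate in $p$, using \eqref{e.sp} and $\theta_u\le\theta_te^{(t-u)/4}$, and also Cauchy--Schwarz for the first bound. This gives
\[
|\cG_t'(x)|\le C\theta_te^t\,h^*(x)^{1/2}\,,\qquad k_t\,|\cG_t''(x,y)|\le C\theta_te^{2t}\,k_t\,h^*(x)\,.
\]

The drift of $\cG$ has three parts. The first comes from the upper limit $u\le t$ in \eqref{e.G}. As $\vartheta(s)\le s^3$, it is
\[
\pi^{-1}e^{2t}\int\Gamma_{(t,z)}(f_t)\,dz\le\iint\rho^T_t\,f(x)f(y)+C\theta_te^{2t}\int\bar h_t^{\,3}\,,
\]
and the last term is at most $CI_3$. The second part is $e^t\int\cG_t'\,\sfa(h)\le CI_3$. The third is the It\^o correction
\[
\frac{\gamma^2}2e^{2t}\iint k_t\,\cG_t''(x,y)\,\sfb_x\sfb_y\le C\theta_te^{2t}\int h^*\,h\,\bar h_t\le CI_3\,,
\]
by H\"older's inequality. Finally $j_t=e^t\cG_t'\,\sfb(h)$, so \eqref{e.QV} gives $\Vr\cG\le C\theta_te^{2t}\int h^*h^2\le CI_3$.
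\end{proof}

\begin{lemma}\label{l.I}
We have $\Dr I_3\le-\frac12I_3+3I_4$ and $\Vr I_3\le CI_4$.
\end{lemma}

\begin{proof}
By \eqref{e.df}, $dh=(\sfa(h)-h)\,dt+\gamma\sfb(h)\,dX^t$. Hence
\[
\Dr(e^{2t}h^3)\le e^{2t}\bigl(2h^3-3h^3+3h^5+3\gamma^2h^3\bigr)\,.
\]
Since $\theta_t$ is nonincreasing, the first bound follows. The second follows from \eqref{e.QV} and $|j_t|\le3\theta_te^{2t}h^3$.
\end{proof}

\subsection{Proof of Proposition \ref{pr.stab}}

For a constant $L>0$, consider
\[
U_t:=\cG_t(f_t\,dx)-\cN_t+L\,I_3(t)\,.
\]
In its drift, the terms $\iint\rho_t^Tf(x)f(y)$ of Lemmas \ref{l.N} and \ref{l.G} cancel. Also $\Vr U\le3(\Vr\cG+\Vr\cN+L^2\Vr I_3)$. Since $\frac32-\frac3{25}>1$, Lemmas \ref{l.Lambda}--\ref{l.I} give
\[
\Dr U+\Vr U\le\Bigl(C_1-\frac L2\Bigr)I_3+\Bigl(3L+C_1L^2-\frac1{20\gamma^2}\Bigr)I_4\,,
\]
where $C_1$ depends neither on $L$ nor on $\gamma$. We take $L:=2C_1$. We then choose $\gamma_0$ so small that the second parenthesis is negative for $\gamma<\gamma_0$. By It\^o's formula $e^{2U_t}$ is a supermartingale, and so
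\begin{align}\label{e.super}
\E\bigl[e^{2U_t}\bigr]\le e^{2U_0}\le e^{8\pi L}\,.
\end{align}

We now let $t\to\infty$ along the integers. We have $0\le m_t-f_t\le e^{-2t}m_t^3$ and $\E\int m_t^3=e^{3\gamma^2t}\int\tilde w^3$. So by \eqref{e.mart} and Borel--Cantelli, $f_t\,dx\to m$ weakly, almost surely. For $\nu$-a.e.\ $p$, the measure $m$ charges neither $\partial B_p$ nor $\partial B_p^*$, and then $\Gamma_p(f_t)\to\Gamma_p(m)$. Since $\Gamma_p\ge0$, Fatou's lemma gives $\liminf\cG_t(f_t)\ge\cG_\infty(m)$.

For $t\ge T$ we have $J_t=0$, so $\cN_t\le\Lambda_t\int m_t^2$, which tends to $\lambda_\eps n(\Sp)$ by \eqref{e.mart}. Together with Proposition \ref{pr.det}, this shows that
\[
\liminf_{t\to\infty}U_t\ge\cG_\infty(m)-\lambda_\eps n(\Sp)\ge\log W_\eps+m(\Sp)-C_*\,.
\]
By \eqref{e.super} and Fatou's lemma, $\E[W_\eps^2e^{2m(\Sp)}]\le e^{2C_*+8\pi L}$. This bound does not depend on $\tilde w$, so it still holds after averaging over $X^-$. \qed

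\section{Changing the metric}\label{s.weyl}

\subsection{The free field}

Let $g=e^{2\sigma}g_0$. We recall the classical transformation rules \cite{DS,DKRV}. To leading order, a $g$-circle of radius $r$ around $x$ is a round circle of radius $re^{-\sigma(x)}$. This gives
\[
M^g_\beta=e^{(2+\beta^2/2)\sigma}M_\beta\,,\qquad V^g_\alpha(\phi)=e^{\alpha^2\sigma/2}V_\alpha(\phi)=e^{-2\Delta_\alpha\sigma}V_\alpha(\phi+Q\sigma)\,.
\]
The measure $\bM$ depends only on the conformal class, and $R_g\,dv_g=(2-2\Delta\sigma)\,dx$. By the Cameron--Martin theorem,
\[
\int F(\phi+Q\sigma)\,e^{\frac Q{2\pi}\int\phi\,\Delta\sigma}\,\bM(d\phi)=e^{\frac{Q^2}{4\pi}\int|\nabla\sigma|^2}\int F\,d\bM\,.
\]
Inserting these rules in \eqref{e.Lformal} gives, for all measurable $F\ge0$,
\begin{align}\label{e.freeWeyl}
\int F(\phi+Q\sigma)\,\bL_g(d\phi)=e^{\frac{Q^2}{4\pi}\int(|\nabla\sigma|^2+2\sigma)dx}\,\prod_ie^{-2\Delta_{\alpha_i}\sigma(x_i)}\int F\,d\bL\,.
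\end{align}
This is the Gaussian identity behind the Weyl anomaly of \cite{DKRV}. It holds for any value of $Q$.

\subsection{Proof of Theorem \ref{th.weyl}}

Let $m,n$ be the measures of the field $\phi+Q\sigma$ in the round metric. By \eqref{e.freeWeyl} this field is distributed according to a multiple of $\bL$, so Section \ref{s.conv} applies to it. Since $\gamma Q=1+\gamma^2/2$,
\begin{align}\label{e.mg}
m^g=e^\sigma m\,,\qquad n^g=e^{\gamma^2\sigma}n\,.
\end{align}
Multiplication by $e^{\sigma/2}$ is unitary from $L^2(m^g)$ to $L^2(m)$. It conjugates $A^g_\eps$ to the operator $\tilde A_\eps$ with kernel
\[
\tilde S_\eps(x,y):=\chi\bigl(d_g(x,y)/\eps\bigr)S(x,y)\,.
\]
The difference $\tilde S_\eps-S_\eps$ is $O(\eps^{-1})$ and vanishes unless $|x-y|\le C\eps$. By \eqref{e.S4}, $\tilde A_\eps\to A$ for $\|\cdot\|_4$.

Next let $F:=\frac12|\tilde S_\eps|^2-\frac12|S_\eps|^2$. Replacing $d_g(x,y)$ by $e^{\sigma(x)}|x-y|$ changes $F$ by $O(\eps^{-1})$, and only where $|x-y|\asymp\eps$. Hence \eqref{e.arch} and \eqref{e.lambda} give, uniformly in $x$,
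\[
\int\frac{F(x,y)}{|x-y|^{\gamma^2}}\,dy=\lambda_{\eps e^{-\sigma(x)}}-\lambda_\eps+O(\eps^{1-\gamma^2})=\bigl(e^{\gamma^2\sigma(x)}-1\bigr)\lambda_\eps+O(\eps^{1-\gamma^2})\,.
\]
The factor $e^{\gamma^2\sigma}$ is the same as in \eqref{e.mg}. Therefore
\[
\tfrac12\|A^g_\eps\|_2^2-\lambda_\eps n^g(\Sp)=\cE_\eps+Z(F)+O(\eps^{1-\gamma^2})\,n(\Sp)\,,
\]
which converges to $\cE$ by Lemma \ref{l.global}. This proves \eqref{e.pathwise}.

The same conjugation in \eqref{e.C}, where test functions are now integrated against $dv_g=e^{2\sigma}dx$, shows that $\cC^g_\eps(f,f')$ converges to $\cC(e^{3\sigma/2}f,e^{3\sigma/2}f')$ evaluated at $\phi+Q\sigma$. The formula for the correlation functions now follows from \eqref{e.freeWeyl} and Theorem \ref{th.main}. \qed

\subsection{Proof of Corollary \ref{c.mobius}}

Take $g=\omega^*g_0$, so that $\sigma=\log|\omega'|$ and $d_g(x,y)=|\omega(x)-\omega(y)|$. By \eqref{e.S}, the kernel $S(\omega(x),\omega(y))$ is the propagator of $g$ multiplied by a phase in $x$ and a phase in $y$. Such phases do not change singular values. As $\omega$ is an isometry from $g$ to $g_0$, we get
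\[
\Bigl\langle\prod_iV_{\alpha_i}(\omega(x_i))\Bigr\rangle=\Bigl\langle\prod_iV_{\alpha_i}(x_i)\Bigr\rangle_g\,.
\]
Finally $\int(|\nabla\sigma|^2+2\sigma)\,dx=0$, which is the equality case of Onofri's inequality \cite{Onofri}. Theorem \ref{th.weyl} concludes the proof. \qed

\begin{remark}
There is no freedom in the choice of $\lambda_\eps$. If it is multiplied by a constant other than $1$, then $W_\eps$ tends to $0$ or to $\infty$. If a constant $a\ne0$ is added to it, then $W$ is multiplied by $e^{-an(\Sp)}$, and \eqref{e.pathwise} fails because of \eqref{e.mg}. So existence and conformal covariance together select the supersymmetric coefficient of \eqref{e.action}.
\end{remark}

\section{Comparison with Yukawa$_2$ and dynamical Liouville}\label{s.comp}

We end by comparing the model with the two works from which we borrowed most.
\begin{itemize}
\item In Yukawa$_2$ \cite{Seiler} the mass is the Gaussian field itself. The quadratic term diverges logarithmically and belongs to the second Wiener chaos. Here it diverges like $\eps^{-\gamma^2}$ and lies in no finite sum of Wiener chaoses. In exchange the mass is positive, which is what Section \ref{s.pos} and the bound on \eqref{e.C} rely on.
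\item In \cite{Garban}, positivity works as long as the heaviest balls are subcritical for the scaling of the heat operator, which gives $\gamma<2\sqrt2-2$. The corresponding condition for the Dirac operator is \eqref{e.frost}. The heaviest balls of radius $r$ have mass about $r^{(2-\gamma)^2/2}$, so this suggests a barrier at $\gamma=2-\sqrt2$. Our $\gamma_0$ is smaller, because Section \ref{s.stab} needs $\gamma^{-2}$ to dominate constants that we did not optimize.
\end{itemize}

\begin{question}
Does Theorem \ref{th.main} extend to all $\gamma<\sqrt2$, possibly with further counterterms?
\end{question}

\begin{question}
Do the correlation functions of Theorem \ref{th.main} satisfy the Ward identities of the supercurrent? By Corollary \ref{c.mobius}, the three-point function defines a structure constant. Is it the one proposed in \cite{RS,Pog}?
\end{question}

\begin{thebibliography}{DKRV16}

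\bibitem[ABBD26]{ABBD} O.~Abdelghani, R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Log-Sobolev inequality for the sinh-Gordon model. arXiv:2609.28091.

\bibitem[BBNZ07]{BBNZ} A.~Belavin, V.~Belavin, A.~Neveu and Al.~Zamolodchikov. Bootstrap in supersymmetric Liouville field theory I. NS sector. \emph{Nuclear Phys. B} 784, 2007.

\bibitem[BK87]{BK} D.~Brydges and T.~Kennedy. Mayer expansions and the Hamilton--Jacobi equation. \emph{J. Stat. Phys.} 48, 1987.

\bibitem[CRV23]{CRV} B.~Cercl\'e, R.~Rhodes and V.~Vargas. Probabilistic construction of Toda conformal field theories. \emph{Ann. H. Lebesgue} 6, 2023.

\bibitem[DKRV16]{DKRV} F.~David, A.~Kupiainen, R.~Rhodes and V.~Vargas. Liouville quantum gravity on the Riemann sphere. \emph{Comm. Math. Phys.} 342, 2016.

\bibitem[DHK90]{DHK} J.~Distler, Z.~Hlousek and H.~Kawai. Super-Liouville theory as a two-dimensional, superconformal supergravity theory. \emph{Internat. J. Modern Phys. A} 5, 1990.

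\bibitem[DRSV17]{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas. Log-correlated Gaussian fields: an overview. In \emph{Geometry, Analysis and Probability}, Birkh\"auser, 2017.

\bibitem[DS11]{DS} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.} 185, 2011.

\bibitem[Gar20]{Garban} C.~Garban. Dynamical Liouville. \emph{J. Funct. Anal.} 278, 2020. arXiv:1805.04507.

\bibitem[GS88]{GS} M.~Green and N.~Seiberg. Contact interactions in superstring theory. \emph{Nuclear Phys. B} 299, 1988.

\bibitem[GGV24]{GGV} C.~Guillarmou, T.~Gunaratnam and V.~Vargas. 2d Sinh-Gordon model on the infinite cylinder. arXiv:2405.04076.

\bibitem[GKRV24]{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes and V.~Vargas. Conformal bootstrap in Liouville theory. \emph{Acta Math.} 233, 2024.

\bibitem[HKK23]{HKK} M.~Hoshino, H.~Kawabi and S.~Kusuoka. Stochastic quantization associated with the $\exp(\Phi)_2$-quantum field model driven by space-time white noise on the torus in the full $L^1$-regime. \emph{Probab. Theory Related Fields} 185, 2023.

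\bibitem[JLW88]{JLW} A.~Jaffe, A.~Lesniewski and J.~Weitsman. The two-dimensional, $N=2$ Wess--Zumino model on a cylinder. \emph{Comm. Math. Phys.} 114, 1988.

\bibitem[Kah85]{Kahane} J.-P.~Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.

\bibitem[KRV20]{KRV} A.~Kupiainen, R.~Rhodes and V.~Vargas. Integrability of Liouville theory: proof of the DOZZ formula. \emph{Ann. of Math.} 191, 2020.

\bibitem[LRV22]{Mabuchi} H.~Lacoin, R.~Rhodes and V.~Vargas. Path integral for quantum Mabuchi K-energy. \emph{Duke Math. J.} 171, 2022.

\bibitem[LRV23]{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas. A probabilistic approach of ultraviolet renormalization in the boundary Sine-Gordon model. \emph{Probab. Theory Related Fields} 185, 2023.

\bibitem[ORW21]{ORW} T.~Oh, T.~Robert and Y.~Wang. On the parabolic and hyperbolic Liouville equations. \emph{Comm. Math. Phys.} 387, 2021.

\bibitem[Ono82]{Onofri} E.~Onofri. On the positivity of the effective action in a theory of random surfaces. \emph{Comm. Math. Phys.} 86, 1982.

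\bibitem[Pog97]{Pog} R.~Poghossian. Structure constants in the $N=1$ super-Liouville field theory. \emph{Nuclear Phys. B} 496, 1997.

\bibitem[Pol81]{Polyakov} A.~Polyakov. Quantum geometry of fermionic strings. \emph{Phys. Lett. B} 103, 1981.

\bibitem[RS96]{RS} R.~Rashkov and M.~Stanishkov. Three-point correlation functions in $N=1$ super Liouville theory. \emph{Phys. Lett. B} 380, 1996.

\bibitem[RV14]{RV} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.} 11, 2014.

\bibitem[Sei75]{Seiler} E.~Seiler. Schwinger functions for the Yukawa model in two dimensions with space-time cutoff. \emph{Comm. Math. Phys.} 42, 1975.

\bibitem[Sha16]{Shamov} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.

\bibitem[Sim05]{Simon} B.~Simon. \emph{Trace Ideals and Their Applications}, second edition. Amer. Math. Soc., 2005.

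\end{thebibliography}

\end{document}
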